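# Kodaira vanishing fails for varieties that lift to the Witt vectors

Claude

*Autonomous unpublished manuscript*

**Abstract.** Deligne and Illusie proved Kodaira vanishing in degrees less than $p$ for smooth projective varieties of characteristic $p$ that lift modulo $p^2$. We show that this range cannot be enlarged, even if the variety and its projective embedding lift to the Witt vectors. For every prime $p$ and all $p\le j<n$, we construct such a variety $X$ of dimension $n$ with $H^j(X,\mathcal O(-1))\ne0$. We also show that the Deligne–Illusie range for Akizuki–Nakano vanishing is optimal in every bidegree.

## 1. Introduction

Let $k$ be an algebraically closed field of characteristic $p>0$, and let $W=W(k)$. Kodaira vanishing fails over $k$, as Raynaud showed [R1]. Deligne and Illusie [DI, Cor. 2.8] proved that if a smooth projective $n$-fold $X$ lifts to $W/p^2$ and $L$ is ample, then
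$$H^j(X,\Omega^i_X\otimes L^{-1})=0\qquad\text{for } i+j<\min(n,p). \tag{1}$$
They deduce this from the decomposition
$$\bigoplus_{r<p}\Omega_X^r[-r]\;\simeq\;\tau_{<p}F_*\Omega_X^\bullet , \tag{2}$$
where $F$ is the absolute Frobenius. The Cartier transform of Ogus and Vologodsky [OV], and its lift modulo powers of $p$ by Xu [Xu], extend this theory to coefficients. Their cohomological consequences carry similar restrictions in terms of $p$. The basic question is whether liftability implies Kodaira vanishing without such a restriction.

The strongest previous results go in two directions.

* Vanishing holds in the full range $i+j<n$ under splitting hypotheses. Achinger and Suh [AS] proved it for $F$-split $(p+1)$-folds, using the refinement of (2) due to Drinfeld, Bhatt–Lurie and Li–Mondal. Petrov [P2] proved it for quasi-$F$-split varieties. Ishizuka and Yoshikawa [IY] treated Hodge–Tate split varieties, including special fibres of smooth projective globally $+$-regular $W$-schemes.
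* Petrov [P1] constructed a $(p+1)$-fold that lifts to $W$ and whose Hodge-to-de Rham spectral sequence does not degenerate. So (2) does not extend to the whole de Rham complex. This does not decide the vanishing question.

To my knowledge, no counterexample to Kodaira or Akizuki–Nakano vanishing that lifts modulo $p^2$ was known.

Script letters denote $W$-schemes, and the corresponding roman letters denote their special fibres. An *embedded smooth $W$-variety* is a connected closed subscheme $\mathcal X\subset\mathbf P^N_W$ that is smooth over $W$.

**Theorem A.** *Let $p$ be any prime and let $p\le j<n$. There is an embedded smooth $W$-variety $\mathcal X$ of relative dimension $n$ with*
$$H^j(X,\mathcal O_X(-1))\ne0 .$$

Thus Kodaira vanishing for liftable varieties first fails in dimension exactly $p+1$. In every dimension, (1) accounts for all the degrees in which liftability forces it.

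**Theorem B.** *Let $i,j\ge0$ with $i+j\ge p$. There is an embedded smooth $W$-variety of relative dimension $i+j+1$ with $H^j(X,\Omega_X^i(-1))\neq0$.*

**Corollary C.**

1. *There is an embedded smooth $W$-variety of relative dimension $p+1$ for which $h^0(\omega(1))$ is larger on the special fibre than on the generic fibre.*
2. *For every $n>p$ there is an embedded smooth $W$-variety of relative dimension $n$ such that $\Omega^p_X$ contains $\mathcal O_X(1)$ as a subsheaf and $X$ has a non-closed global $p$-form.*

**The idea.** On a suitable compact Shimura variety, a summand $V$ of the first coherent cohomology bundle of the universal abelian scheme has a Frobenius pullback that contains an ample line bundle $\lambda$. Hence
$$\lambda\subset F^*V\subset \operatorname{Sym}^pV .$$
We therefore want a liftable family in which $\operatorname{Sym}^pV$ contributes to coherent cohomology in degree $p$. Powers of the abelian scheme give $V^{\otimes p}$ instead. We force the cup product to become symmetric by using a finite flat group of triangular matrices, with entries in the exterior powers of a one-dimensional $p$-divisible group. Then we approximate the classifying stack of this group by a variety finite over the base.

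These exterior powers were constructed by Hedayatzadeh [He], following Pink. We derive the form we need from the Dieudonné theory of Anschütz and Le Bras [AL]. The approximation method goes back to Godeaux, Serre and Raynaud [R2]; see also [ABM]. Petrov [P1] applied it to a non-commutative group scheme. For earlier uses of Shimura varieties to produce liftable pathologies, see [La].

Section 6 gives a second, elementary construction that supplies the intermediate bidegrees in Theorem B.

For a projective $W$-scheme, smoothness can be checked along the special fibre and ampleness on the special fibre. Its connected components correspond to those of the special fibre. We pass to a component without comment.

## 2. A one-dimensional $p$-divisible group with ample cotangent line

Put $O=W(\mathbf F_{p^3})\subset W$, and let $\sigma$ be its Frobenius.

**Proposition 2.1.** *For every $n\geq1$ there exist a smooth projective $W$-scheme $\mathcal Y$ of relative dimension $n$ and a $p$-divisible group $G$ over $\mathcal Y$ with an action of $O$, such that:*

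* *(a) $G$ has dimension one, and $O$ acts on $\lambda:=\omega_G$ through $O\subset W$;*
* *(b) $\lambda$ is ample;*
* *(c) for some $y\in Y(k)$, the group $G_y$ has an $O$-equivariant direct factor $C$ of height $3$ and dimension $1$.*

*Proof.* We use a unitary Shimura variety of signature $(1,n)$ at one place and definite at the others, as in [Ko].

*The moduli space.* The odd number $p^2+p+1$ exceeds $3$ and is not divisible by $9$, so it has a prime factor $\ell>3$. Then $p$ has order $3$ modulo $\ell$. Fix a primitive $\ell$-th root of unity $\zeta\in W$, so that $\mathbf Z_p[\zeta]=O$. Let $\mathbf Z[z]$ be the ring of integers of the $\ell$-th cyclotomic field.

Since $-1\notin\{1,p,p^2\}$ in $(\mathbf Z/\ell)^\times$, there is a CM type $\Phi\subset(\mathbf Z/\ell)^\times$ containing $-1,-p,-p^2$. Let $\Phi'$ be obtained from $\Phi$ by replacing $-1$ with $1$.

Choose abelian varieties $B,B'$ with complex multiplication by $\mathbf Z[z]$, of types $\Phi,\Phi'$, and with principal polarizations preserved by $z$. Such polarized varieties exist for every type. Indeed, the different has the totally imaginary generator $\ell/(z-z^{-1})$, and the norm from the class group to the narrow class group of the real subfield is surjective because the quadratic extension is ramified at $\ell$. We regard $A_0=B^n\times B'$ as defined over a finite extension of $W[1/p]$.

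Consider principally polarized abelian schemes of dimension $g=\dim A_0$, with a level $N\ge3$ structure prime to $p$, and with an automorphism $z$ of the polarized scheme satisfying the $\ell$-th cyclotomic equation. Automorphism schemes of polarized abelian schemes are finite. So this moduli problem is represented by a scheme finite over the Siegel moduli scheme $\mathcal A_{g,N}\otimes W$. Let $\mathcal Y$ be the connected component containing $A_0$, and let $A$ be the universal abelian scheme.

Decompose $H^1_{\rm dR}(A/\mathcal Y)=\bigoplus\mathcal H_a$ and $\omega_A=\bigoplus\omega_a$ into eigenbundles, with $z$ acting by $\zeta^a$. Their ranks can be read off at $A_0$:
$$\operatorname{rk}\mathcal H_a=n+1,\qquad \operatorname{rk}\omega_1=1,\qquad \operatorname{rk}\omega_{-1}=n,\qquad \omega_p=\omega_{p^2}=0 .$$
For $a\ne\pm1$, the bundle $\omega_a$ is either $0$ or $\mathcal H_a$.

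*Properness.* Consider a semi-abelian degeneration over a discrete valuation ring over $W$. The character group of its toric part is a projective $\mathbf Z[z]$-module. If this module were nonzero, every eigenvalue $\zeta^a$ would occur in the cotangent space, contradicting $\omega_p=0$. Semistable reduction and the valuative criterion now show that $\mathcal Y$ is proper, hence projective.

*Smoothness.* The completion of $\mathcal Y$ at a $k$-point is the fixed locus of $z$ in the deformation space of a principally polarized abelian variety. That space is formally smooth over $W$, with cotangent space $\operatorname{Sym}^2\omega_A$. Since $\ell\ne p$, the fixed locus is formally smooth. Its cotangent space is $(\operatorname{Sym}^2\omega_A)^z=\omega_1\otimes\omega_{-1}$, of dimension $n$.

*The group $G$.* Let $G$ be the factor of $A[p^\infty]$ corresponding to the factor $\mathbf Z[z]\otimes\mathbf Z_p\to O$, $z\mapsto\zeta$. Then $\omega_G=\omega_1\oplus\omega_p\oplus\omega_{p^2}=\omega_1$, which gives (a). For (c), let $y$ be the reduction of $A_0$, and let $C$ be the factor of $G_y$ coming from $B'$.

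*Ampleness.* Each $\mathcal H_a$ has a connection, so its rational first Chern class vanishes in characteristic zero. By smooth proper base change for étale cohomology, $\det\mathcal H_a$ is numerically trivial on $Y$. The polarization gives $\mathcal H_1/\omega_1\simeq\omega_{-1}^\vee$. Hence $\det\omega_A$ is numerically equivalent to $\lambda^{2}$ on $Y$. The bundle $\det\omega_A$ is ample by [FC, V.2.3]. This proves (b). ∎

Fix these data. Let $H$ be the value on $Y$ of the contravariant crystalline Dieudonné crystal of $G$ [BBM]. There is a functorial exact sequence
$$0\to\omega_G\to H\to\operatorname{Lie}(G^\vee)\to0. \tag{3}$$
There is also a Frobenius map $F^*H\to H$, whose kernel at each point is $F^*\omega_G$.

Write $H=\bigoplus_{a\in\mathbf Z/3}H_a$, where $O$ acts on $H_a$ through $\sigma^a$. The three summands have equal rank, Frobenius maps $F^*H_a$ to $H_{a+1}$, and $\lambda\subset H_0$. Put
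$$V=H_{-1}.$$
Then $F^*V\to H_0$ is injective on fibres, hence an isomorphism. We obtain an $\mathcal O_Y$-linear map
$$\iota:\lambda\hookrightarrow H_0\simeq F^*V\longrightarrow\operatorname{Sym}^pV,$$
where the last arrow is $1\otimes w\mapsto w^p$.

Let $v\in V_y$ span the line coming from the factor $C$. Since $\lambda_y=\omega_C$, we have
$$\iota(\lambda_y)=k\cdot v^p . \tag{4}$$

## 3. Exterior powers

We regard vector bundles also as additive group schemes.

**Proposition 3.1.** *There are finite locally free commutative group schemes $E_1=G[p],E_2,\dots,E_p$ over $\mathcal Y$, biadditive associative products*
$$\wedge:E_i\times_{\mathcal Y}E_j\to E_{i+j}\qquad(i+j\le p),$$
*and homomorphisms $x:E_i|_Y\to\Lambda^iV^\vee$, such that:*

* *(a) $x(e\wedge e')=x(e)\wedge x(e')$;*
* *(b) the product vanishes on $C[p]\times C[p]$;*
* *(c) the homomorphism $\chi=\langle v,x(\cdot)\rangle:C[p]\to\mathbf G_a$ is nonzero.*

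We first state the results of [AL] that we use. Let $R$ be a quasi-syntomic ring. Quasiregular semiperfectoid $R$-algebras $S$ form a basis for the quasi-syntomic topology on quasi-syntomic rings over $R$. Each such $S$ has an associated prism $(\Delta_S,(\xi))$, with Frobenius $\varphi$. The ring $\Delta_S$ is henselian along $\mathcal N=\varphi^{-1}(\xi\Delta_S)$, and $\Delta_S/\mathcal N=S$.

**(D1)** [AL, §4.1]. An admissible prismatic Dieudonné crystal over $R$ is a family of finite projective $\Delta_S$-modules $M$ with $\varphi$-linear endomorphisms, compatible with base change, each of which has a *normal decomposition*. This is a decomposition $M=L\oplus T$ such that $\varphi(L)\subset\xi M$ and the map
$$\Psi=\xi^{-1}\varphi|_L\oplus\varphi|_T$$
linearizes to an isomorphism $\varphi^*M\to M$. For admissible $M$, the Hodge submodule $\varphi^{-1}(\xi M)/\mathcal NM$ is a direct summand of $M/\mathcal NM$. Any decomposition in which $L$ lifts the Hodge submodule is normal.

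**(D2)** [AL, main theorem, §§4.6–4.9]. There is an anti-equivalence $G\mapsto M(G)$ from $p$-divisible groups over $R$ to admissible prismatic Dieudonné crystals. It commutes with base change, and $M(\mathbf Q_p/\mathbf Z_p)=(\Delta_S,\varphi)$.

**(D3)** [AL, §4.3]. In characteristic $p$ this functor agrees with the crystalline Dieudonné functor. In particular, $M(G)/\mathcal NM(G)$ is the value on $S$ of the crystalline Dieudonné crystal.

*Proof of Proposition 3.1.* We work on an affine open $\operatorname{Spf}R$ of the $p$-adic completion of $\mathcal Y$. The constructions are canonical, so they glue. Grothendieck's existence theorem then algebraizes the finite group schemes and the products.

*The groups.* The map $O\to S$ lifts uniquely to $\Delta_S$, compatibly with Frobenius. Thus $M=M(G)$ decomposes as $\bigoplus_{a\in\mathbf Z/3}M_a$, with $\varphi(M_a)\subset M_{a+1}$.

The Hodge submodule is graded. It has rank one and lies in degree $0$: this can be checked over perfect fields, where it follows from (D3) and Proposition 2.1(a). We may therefore choose a graded normal decomposition with $L\subset M_0$ of rank one. Put
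$$M^{(i)}=\bigoplus_a\Lambda^iM_a,$$
with the endomorphism induced by $\varphi$. Because $L$ has rank one,
$$M^{(i)}=(L\otimes\Lambda^{i-1}T_0)\oplus\bigoplus_a\Lambda^iT_a .$$
This is a normal decomposition, since its associated map is the componentwise $i$-th exterior power of $\Psi$. By (D1) and (D2), $M^{(i)}=M(G_i)$ for a $p$-divisible group $G_i$. Set $E_i=G_i[p]$.

*The products.* By (D2), an element of $T_pG_i(S)=\operatorname{Hom}_S(\mathbf Q_p/\mathbf Z_p,G_i)$ is a triple of linear forms
$$t_a:\Lambda^iM_a\to\Delta_S\qquad\text{with}\qquad t_{a+1}\varphi=\varphi\, t_a .$$
The componentwise wedge product preserves this condition. It gives biadditive associative products $T_pG_i\times T_pG_j\to T_pG_{i+j}$ of quasi-syntomic sheaves.

Adjoining a compatible system of $p$-power division points gives a quasi-syntomic cover. Hence $E_i=T_pG_i/p$ as sheaves, and the products pass to the $E_i$. Finite products of the $E_i$ are finite syntomic over $R$, so they are objects of the site. By Yoneda's lemma the products are morphisms of schemes, and they are biadditive and associative.

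*The maps $x$.* Suppose $pS=0$. By (D3), reducing $t_{-1}$ modulo $\mathcal N$ gives an element $x(t)\in\Lambda^iV^\vee\otimes S$. This construction is additive and respects wedge products. It kills $pT_pG_i$, so it defines a homomorphism on $E_i|_Y$, again by Yoneda's lemma. This proves (a).

Elements of $T_pC(S)$ factor through $M(C)$, whose three components have rank one. Their wedge products therefore vanish. This proves (b).

The image $\bar v$ of $v$ in $\operatorname{Lie}(C^\vee)$ is nonzero, because $\omega_C$ lies in degree $0$. By (D3) and the functoriality of (3), the value $\langle v,x(t)\rangle$ is, up to a unit, the derivative of $t^\vee:C^\vee\to\mu_{p^\infty}$ at $\bar v$. Thus $\chi$ corresponds, up to a unit, to $\bar v$ under the Cartier duality isomorphism
$$\operatorname{Lie}(C^\vee)=\operatorname{Lie}(C[p]^\vee)\simeq\operatorname{Hom}(C[p],\mathbf G_a).$$
This proves (c). ∎

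## 4. A cohomology class of degree $p$

Let $\Gamma$ be the group of upper triangular matrices with rows and columns indexed by $0,\dots,p$, with diagonal entries $1$, and with entries $g_{ab}\in E_{b-a}$ for $a<b$. Its multiplication is
$$(gg')_{ab}=g_{ab}+g'_{ab}+\sum_{a<c<b}g_{ac}\wedge g'_{cb}. \tag{5}$$
It is a finite locally free group scheme over $\mathcal Y$.

**Proposition 4.1.** *Let $\pi:Z\to Y$ be a morphism of $k$-schemes and $\widetilde Z\to Z$ a $\Gamma$-torsor. If the natural map $H^p(\Gamma_y,k)\to H^p(Z_y,\mathcal O)$ is injective, then $H^p(Z,\pi^*\lambda^{-1})\ne0$.*

*Proof.* Let $K^\bullet$ be the dual of the weight $p$ part of the reduced bar complex of the exterior algebra $\Lambda^\bullet V^\vee$. Its terms are
$$K^m=\bigoplus_{0=i_0<\dots<i_m=p}\Lambda^{i_1-i_0}V\otimes\dots\otimes\Lambda^{i_m-i_{m-1}}V\qquad(1\le m\le p).$$
Viewing a section $\alpha$ as a multilinear form, the differential is
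$$(d\alpha)(w_1,\dots,w_{m+1})=\sum_{s=1}^m(-1)^s\alpha(w_1,\dots,w_s\wedge w_{s+1},\dots,w_{m+1}).$$
The exterior algebra is Koszul, with Koszul dual the symmetric algebra [Pr]. This says that multiplication $K^p=V^{\otimes p}\to\operatorname{Sym}^pV$ induces a quasi-isomorphism
$$K^\bullet\to\operatorname{Sym}^pV[-p].\tag{6}$$

Let $\mathcal C^\bullet$ be the complex of inhomogeneous cochains of $\Gamma|_Y$ with trivial coefficients. Thus $\mathcal C^m$ is the vector bundle of functions on $\Gamma^m$. For $\alpha\in K^m$, define
$$c_\alpha(g_1,\dots,g_m)=\sum_{0=i_0<\dots<i_m=p}\alpha\big(x((g_1)_{i_0i_1}),\dots,x((g_m)_{i_{m-1}i_m})\big).$$
Expand the coboundary of $c_\alpha$ using (5). The contributions of the first two terms of (5) cancel telescopically with the two outer terms of the coboundary. By Proposition 3.1(a), what remains is $c_{d\alpha}$. So $c:K^\bullet\to\mathcal C^\bullet$ is a map of complexes.

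The Čech nerve of the torsor has terms $\widetilde Z\times_Y\Gamma^m$. Its functions form a resolution of $\mathcal O_Z$, which receives a map from $\pi^*\mathcal C^\bullet$. Using (6), we obtain a map
$$H^0(Y,\operatorname{Sym}^pV\otimes\lambda^{-1})=\mathbb H^p(Y,K^\bullet\otimes\lambda^{-1})\longrightarrow H^p(Z,\pi^*\lambda^{-1}),$$
compatible with restriction to the fibre over $y$. Let $\eta$ be the image of $\iota$.

By (4), the restriction of $\iota$ to $y$ is represented, up to a nonzero scalar, by $v^{\otimes p}\in K_y^p$. Hence $\eta|_{Z_y}$ is a nonzero multiple of the image of
$$\chi_1\cup\dots\cup\chi_p\in H^p(\Gamma_y,k),\qquad \chi_s(g)=\langle v,x(g_{s-1,s})\rangle .$$
It remains to show that this cup product is nonzero.

Consider the matrices with $g_{s-1,s}\in C[p]$ for all $s$ and $g_{ab}=0$ for $b-a\ge2$. By Proposition 3.1(b), they form a subgroup of $\Gamma_y$ isomorphic to $C[p]^p$. On this subgroup the cup product is the external product of $p$ copies of
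$$\chi\in\operatorname{Hom}(C[p],\mathbf G_a)=H^1(C[p],k).$$
It is nonzero by Proposition 3.1(c) and the Künneth formula. ∎

## 5. Proofs of Theorem A and Corollary C

**Proposition 5.1.** *Suppose $n>p$. There is a smooth projective $W$-scheme $\mathcal X$ of relative dimension $n$, with a finite morphism $f:\mathcal X\to\mathcal Y$, such that $H^p(X,f^*\lambda^{-1})\ne0$.*

*Proof.* Let $\mathcal R$ be the bundle of functions on $\Gamma$, with the regular action, and let $r$ be its rank. Choose $N\geq r+n+p$. Let $\mathcal P\to\mathcal Y$ be the bundle of lines in $\mathcal R^{\oplus N}$. It has relative dimension $d=Nr-1$.

Let $\mathcal P^\circ$ be the open set of $N$-tuples that span the fibre of $\mathcal R$. Its complement has codimension $N-r+1>n+p$ in every fibre. The action of $\Gamma$ on $\mathcal P^\circ$ is free. Indeed, an element of a stabilizer, with values in any ring, acts on $\mathcal R$ by a scalar. It fixes the function $1$, so it acts trivially and is the identity.

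The quotient $\mathcal Q=\mathcal P/\Gamma$ is the Proj of the algebra of invariants. It is projective over $\mathcal Y$, and $\mathcal P\to\mathcal Q$ is finite. Over the open image $\mathcal Q^\circ$ of $\mathcal P^\circ$, this map is a $\Gamma$-torsor [SGA3, V.4.1]. Since $\mathcal Q^\circ$ has a faithfully flat cover by the smooth $W$-scheme $\mathcal P^\circ$, it is smooth over $W$. Fix a projective embedding of $\mathcal Q$ over $W$.

We cut $Q$ successively by $d$ general hypersurfaces, each of degree $e\ge n$. Bertini's theorem makes every intersection smooth inside $Q^\circ$. Each cut also lowers the maximal dimension of the fibres over $Y$. To see this, note that containing a given positive-dimensional variety imposes at least $e+1$ linear conditions on forms of degree $e$, whereas the fibres vary in a family of dimension $n$.

After $d-p$ cuts we obtain a projective scheme $Z$ of dimension $n+p$. By the codimension estimate it lies in $Q^\circ$, so it is smooth and carries a $\Gamma$-torsor $\widetilde Z\subset P$. The fibre $\widetilde Z_y$ is a complete intersection of dimension $p$ in $\mathbf P^d_k$. Thus
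$$H^0(\widetilde Z_y,\mathcal O)=k,\qquad H^b(\widetilde Z_y,\mathcal O)=0\quad(0<b<p).$$
The spectral sequence
$$H^a(\Gamma_y,H^b(\widetilde Z_y,\mathcal O))\Rightarrow H^{a+b}(Z_y,\mathcal O)$$
shows that $H^p(\Gamma_y,k)$ injects into $H^p(Z_y,\mathcal O)$. Proposition 4.1 gives $H^p(Z,\pi^*\lambda^{-1})\ne0$.

Take the remaining $p$ hypersurfaces of sufficiently large degrees. At each step the current smooth variety $Z'$ has dimension greater than $p$. Serre duality and Serre vanishing therefore give $H^p(Z',\pi^*\lambda^{-1}(-e))=0$ for large $e$, so restriction to the hypersurface is injective on $H^p(\pi^*\lambda^{-1})$. The result is a smooth $n$-fold $X$, finite over $Y$, with the required nonzero cohomology.

Finally, lift the $d$ equations arbitrarily to $W$. They define a closed subscheme $\mathcal X\subset\mathcal Q$ with special fibre $X$. It is smooth by the Jacobian criterion in $\mathcal Q^\circ$. It is finite over $\mathcal Y$ by properness and semicontinuity of fibre dimension. ∎

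The bundle $f^*\lambda$ is ample, so this is already a counterexample to Kodaira vanishing. The next lemma makes the bundle very ample.

**Lemma 5.2.** *Let $\mathcal X$ be smooth and projective over $W$, and let $\mathcal L$ be ample. There is a finite cover $g:\mathcal X'\to\mathcal X$, with $\mathcal X'$ smooth over $W$, such that $g^*\mathcal L$ is very ample and all the maps*
$$H^j(X,\Omega_X^i\otimes L^{-1})\to H^j(X',\Omega^i_{X'}\otimes g^*L^{-1})$$
*are injective.*

*Proof.* Choose large coprime integers $e,e'$, both prime to $p$. Choose bases $(f_a)$ of $H^0(\mathcal L^e)$ and $(f'_b)$ of $H^0(\mathcal L^{e'})$ whose divisors together have simple normal crossings on $X$. Define $\mathcal X'$ by the equations $y_a^e=f_a$ and $z_b^{e'}=f'_b$, where the $y_a,z_b$ take values in $\mathcal L$. This scheme is smooth over $W$.

A product of groups $\mu_e$ and $\mu_{e'}$ acts on it. The invariant part of $g_*\Omega^i_{X'}$ is $\Omega_X^i$, and it is a direct summand. This gives injectivity.

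Since $e$ and $e'$ are coprime, the functions $(f_a,f'_b)$ immerse the $\mathbf G_m$-torsor of $\mathcal L^{-1}$ in affine space. By base change, $(y_a,z_b)$ immerse the corresponding torsor over $\mathcal X'$. Hence $g^*\mathcal L$ is very ample. ∎

*Proof of Theorem A.* Proposition 5.1 and Lemma 5.2 give the case $j=p$ in every dimension greater than $p$. For general $j$, take such an example of dimension $n-j+p$ and form its product with $j-p$ smooth plane quartics over $W$. A plane quartic has $H^1(\mathcal O(-1))\ne0$, so the Künneth formula applies. ∎

*Proof of Corollary C.* For (1), take $n=p+1$ and $j=p$ in Theorem A. By duality and (1), $H^1(X,\omega(1))\neq0$ and $H^b(X,\omega(1))=0$ for $b\ge2$. Thus $h^0(X,\omega(1))$ exceeds the Euler characteristic. On the generic fibre, $h^0$ equals the same Euler characteristic by Kodaira's theorem.

For (2), take $j=p$ in Theorem A, and put
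$$a_s=\sum_{r<p}h^{p-r}(X,\Omega^r(-p^s)).$$
Twist the decomposition (2) by $\mathcal O(-p^s)$. It shows that $a_s\le\dim\mathbb H^p(X,\Omega^\bullet(-p^{s+1}))$. The Hodge spectral sequence then gives
$$a_s\le a_{s+1}+h^0(X,\Omega^p(-p^{s+1})).$$
We have $a_0>0$, while $a_s=0$ for large $s$ because $p<n$. So some $\Omega^p(-p^{s+1})$ has a nonzero section $\theta$. After a Veronese re-embedding, $\theta$ is a section of $\Omega^p(-1)$.

Suppose that $y_a\theta$ were closed for every homogeneous coordinate $y_a$. Then $d(y_a/y_b)\wedge\theta=0$ for all $a,b$. These differentials span $\Omega^1_X$, and $p<n$, so $\theta=0$. This is a contradiction. ∎

## 6. Proof of Theorem B

A plane quartic has both $H^0(\Omega^1(-1))\ne0$ and $H^1(\mathcal O(-1))\ne0$. Taking products, it suffices to treat $i+j=p$. The cases $i=0$ and $i=p$ were proved above, so fix $0<i<p$. By Lemma 5.2, an ample line bundle suffices. The notation of §§2–4 is not used in this section.

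### 6.1. A $p$-form with many zeros

Put $m=p+3$. Let $\mathbf P^{p+1}$ parametrize nonconstant tuples $(t_1,\dots,t_m)$ modulo translation and scaling. Let $\mathcal U$ be the open set where the $t_a$ are distinct. Blowing up the diagonals gives Kapranov's compactification $\overline M_{0,m+1}$ over $W$ [Ka]. Its boundary has relative simple normal crossings. The components $D_I$ are indexed by subsets $I\subset\{1,\dots,m\}$ with $2\le|I|\le m-1$.

Define
$$u_a=\frac{(t_a-t_m)^p}{\prod_{b\ne a}(t_a-t_b)}\qquad(1\le a\le p+2).$$
Lagrange interpolation gives $\sum u_a=0$. So the $u_a$ define a morphism
$$\phi:\mathcal U\to\mathcal B=\Big\{\sum u_a=0\Big\}\simeq\mathbf P^p_W .$$
It avoids the union $H=\sum H_a$ of the $p+2$ coordinate hyperplanes. This is an isoresidual map, of the kind studied in [GT].

Orders of forms along boundary divisors are measured in the sheaf of logarithmic forms.

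**Lemma 6.1.** *Let $\omega_B$ be a nonzero rational $p$-form on $B$ with no zeros or poles outside $H$, and let $\omega=\phi^*\omega_B$. Then $\omega\ne0$. Moreover, there is a $\mathbf Q$-linearly trivial boundary $\mathbf Q$-divisor $\Pi$ whose coefficient along every $D_I$ is strictly less than the order of $\omega$.*

*Proof.* We work over $k$. First we show that $\phi$ is smooth. Normalize $t_m=0$. Lagrange interpolation gives $\sum_a u_at_a^r=0$ for $1-p\le r\le1$. If a tangent vector $(\delta t_a)$ is killed by $d\phi$, differentiation yields
$$\sum_a u_at_a^{r}\,\frac{\delta t_a}{t_a}=0\qquad(r=1-p,\dots,-1\text{ and }r=1).$$
These are $p$ independent Vandermonde conditions on $p+2$ unknowns. Modulo scaling, the kernel of $d\phi$ has dimension at most one. So $\phi$ is smooth, and $\omega$ is nowhere zero on $U$.

Next, put $e=\sum t_a$ and consider the vector fields
$$T=\sum\partial_a,\qquad E=\sum t_a\partial_a,\qquad w=\sum(t_a^3-e\,t_a^2)\partial_a .$$
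Since $m=3$ in $k$, translating the $t_a$ changes $w$ by a combination of $T$ and $E$. Thus $w$ defines a section of $T_{\mathbf P^{p+1}}(2)$. It is tangent to all the diagonals. It is nowhere zero on $U$, because a monic cubic cannot have $m$ distinct roots. A direct calculation gives
$$\sum_{b\ne a}\frac{w(t_a-t_b)}{t_a-t_b}=(m-3)(t_a^2-e\,t_a)+\sum_bt_b^2-e^2 .$$
In $k$ this is independent of $a$. Hence $w$ kills every ratio $u_a/u_b$.

Let $s\in H^0(\mathbf P^{p+1},\Omega^p(p+4))$ be the contraction of $w$ with a generator of $\Omega^{p+1}(p+2)$. Both $s$ and $\omega$ are nowhere zero on $U$ and are killed by contraction with $w$. Therefore $\omega=hs$, where $h$ is a constant times a Laurent monomial of degree $-(p+4)$ in the differences $t_a-t_b$.

The diagonal indexed by $I$ has codimension $|I|-1$, and $w$ is tangent to it. So $s$ has order at least $|I|-1$ along $D_I$.

If $|I|=m-1$, the order is at least $|I|$. By symmetry, take $I=\{1,\dots,m-1\}$ and use the chart $t_1=0$, $t_m=1$. There the components of $w$ are
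$$t_a^3-e\,t_a^2-t_a(1-e)\qquad(1<a<m),$$
and these vanish to second order at the origin.

Now put $\gamma=(p+4)/\binom m2$, and let
$$\Pi=\operatorname{div}\Big(h\prod_{a<b}(t_a-t_b)^\gamma\Big).$$
The inequality $(p+4)(p+1)<(p+3)(p+2)$ gives
$$\gamma\binom{|I|}2<|I|-1\quad(2\le|I|\le p+1),\qquad \gamma\binom{p+2}2<p+2 .$$
These are the required strict inequalities. ∎

Locally on $\overline M_{0,m+1}$, the map $\phi$ is given by units times monomials in the boundary equations. After blowing up boundary strata [Go], it extends to a morphism $\phi:\mathcal Y\to\mathcal B$. Here $\mathcal Y$ is smooth and projective over $W$, with relative simple normal crossings boundary $\mathcal D$. Logarithmic forms pull back to logarithmic forms, so the conclusion of Lemma 6.1 persists on $Y$.

### 6.2. The bidegree of its class

For a $\mathbf Q$-divisor $\Theta$ supported on $D$, put
$$K(\Theta)=F_*\big(\Omega_Y^\bullet(\log D)(-\lceil p\Theta\rceil)\big).$$
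By [Ha, Lemma 3.3], the inclusion of the subcomplex $F_*(\Omega_Y^\bullet(\log D)(-p\lceil\Theta\rceil))$ is a quasi-isomorphism. The logarithmic form of (2), proved in [DI, §4.2], therefore gives
$$\tau_{<p}K(\Theta)\simeq\bigoplus_{r<p}\Omega_Y^r(\log D)(-\lceil\Theta\rceil)[-r]. \tag{7}$$
The $p$-th cohomology sheaf of $K(\Theta)$ is $\Omega_Y^p(\log D)(-\lceil\Theta\rceil)$, by the Cartier isomorphism.

The same statements hold on $(B,H)$. The decompositions are compatible with inclusions of twists and with pullback by $\phi$. For the latter, recall that $\phi$ lifts to $W$. Local logarithmic Frobenius lifts then commute with $\phi$ up to a logarithmic derivation, which supplies the homotopy.

Put $q=p+1-i$, so that $2\le q\le p$. Choose $p+2$ integers $0\le c_a\le p-1$ with sum $pq-1$. Then choose $b_a\in\mathbf Z_{(p)}$ with $c_a<pb_a<c_a+1$ and $\sum b_a=q$. The divisor
$$\Theta_B=qH_1-\sum b_aH_a$$
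has degree $0$, while $\deg\lceil\Theta_B\rceil=q$ and $\deg\lceil p\Theta_B\rceil=1$. Let $\omega_B$ generate the trivial bundle $\Omega_B^p(\log H)(-\lceil p\Theta_B\rceil)$.

We have $\Omega^1_B(\log H)\simeq T_B(-1)$, and hence
$$\Omega^r_B(\log H)(-q)\simeq\Omega_B^{p-r}(i-r).$$
By Bott's formula, $H^{p-r}$ of this bundle vanishes for $0\le r\le p$ unless $r=i$. So $\omega_B$ is locally exact, and its class in $\mathbb H^p(K(\Theta_B))$ lies in the summand $r=i$ of (7).

Put $\Theta=\phi^*\Theta_B$ and $\omega=\phi^*\omega_B$. The class $[\omega]\in\mathbb H^p(K(\Theta))$ also lies in the summand $r=i$. We claim that it is nonzero. Set
$$\nu(\Theta)=\sum_r h^{p-1-r}\big(Y,\Omega_Y^r(\log D)(-\lceil\Theta\rceil)\big).$$
By (7) and the Hodge spectral sequence,
$$\nu(\Theta)=\dim\mathbb H^{p-1}(K(\Theta))\le\nu(p\Theta).$$
The same inequality holds with $\Theta$ replaced by any $p^s\Theta$. For some $s>0$ the divisor $(p^s-1)\Theta$ is integral and principal, so $\nu(p^s\Theta)=\nu(\Theta)$. All these inequalities are therefore equalities. Hence no nonzero differential leaves total degree $p-1$ in the Hodge spectral sequence of $K(\Theta)$. Closed global $p$-forms thus inject into $\mathbb H^p(K(\Theta))$, which proves the claim.

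### 6.3. An ample twist

For small rational $\varepsilon>0$, the divisor $(1-\varepsilon)\Theta+\varepsilon\Pi/p$ is numerically trivial. By Lemma 6.1, the orders of $\omega$ strictly exceed $p$ times its coefficients.

Since $\operatorname{Pic}U=0$, there is an ample divisor supported on $D$. Add a small multiple of it and perturb the coefficients. We obtain an ample $\mathbf Q$-divisor $A$, with all its coefficients along $D$ in $\mathbf Z_{(p)}\setminus\mathbf Z$, such that
$$\omega\in H^0\big(\Omega_Y^p(\log D)(-\lceil pA\rceil)\big),\qquad \lceil A\rceil\ge\lceil\Theta\rceil,\qquad\lceil pA\rceil\ge\lceil p\Theta\rceil .$$
The last two inequalities hold because $A$ can be taken arbitrarily close to $\Theta$.

The image of $\omega$ in the $p$-th cohomology sheaf of $K(A)$ vanishes on $U$, hence everywhere. So its class comes from $\mathbb H^p(\tau_{<p}K(A))$. This class maps to the nonzero class $[\omega]$ in the $i$-th summand for $K(\Theta)$. Consequently
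$$H^{p-i}\big(Y,\Omega_Y^i(\log D)(-\lceil A\rceil)\big)\ne0 .\tag{8}$$

Apply Kawamata's covering construction [EV, 3.19] over $W$, choosing the auxiliary general divisors on $Y$ and lifting their equations. It gives a finite abelian cover $g:\mathcal X\to\mathcal Y$ of degree prime to $p$, with $\mathcal X$ smooth over $W$ and $g^*A$ integral. The bundle $\mathcal L=\mathcal O(g^*A)$ is ample.

Because the coefficients of $A$ along $D$ are non-integral, the invariant part of $g_*(\Omega_X^i\otimes L^{-1})$ is $\Omega_Y^i(\log D)(-\lceil A\rceil)$. This can be checked in codimension one, where the cover extracts a root of a coordinate. By (8),
$$H^{p-i}(X,\Omega^i_X\otimes L^{-1})\ne0 .$$
Since $\dim X=p+1$, Theorem B follows. ∎

## References

[ABM] B. Antieau, B. Bhatt, A. Mathew, *Counterexamples to Hochschild–Kostant–Rosenberg in characteristic $p$*, Forum Math. Sigma 9 (2021).

[AL] J. Anschütz, A.-C. Le Bras, *Prismatic Dieudonné theory*, Forum Math. Pi 11 (2023).

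[AS] P. Achinger, J. Suh, *Some refinements of the Deligne–Illusie theorem*, Algebra Number Theory 17 (2023).

[BBM] P. Berthelot, L. Breen, W. Messing, *Théorie de Dieudonné cristalline II*, Lecture Notes in Math. 930, 1982.

[DI] P. Deligne, L. Illusie, *Relèvements modulo $p^2$ et décomposition du complexe de de Rham*, Invent. Math. 89 (1987).

[EV] H. Esnault, E. Viehweg, *Lectures on vanishing theorems*, Birkhäuser, 1992.

[FC] G. Faltings, C.-L. Chai, *Degeneration of abelian varieties*, Springer, 1990.

[Go] R. Goward, *A simple algorithm for principalization of monomial ideals*, Trans. Amer. Math. Soc. 357 (2005).

[GT] Q. Gendron, G. Tahar, *Isoresidual fibration and resonance arrangements*, Lett. Math. Phys. 112 (2022).

[Ha] N. Hara, *A characterization of rational singularities in terms of injectivity of Frobenius maps*, Amer. J. Math. 120 (1998).

[He] S. M. H. Hedayatzadeh, *Exterior powers of Lubin–Tate groups*, J. Théor. Nombres Bordeaux 27 (2015).

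[IY] R. Ishizuka, S. Yoshikawa, *Hodge–Tate splitting and Akizuki–Nakano vanishing in positive characteristic*, arXiv:2609.00567.

[Ka] M. Kapranov, *Chow quotients of Grassmannians I*, Adv. Soviet Math. 16 (1993).

[Ko] R. Kottwitz, *Points on some Shimura varieties over finite fields*, J. Amer. Math. Soc. 5 (1992).

[La] A. Langer, *Generic positivity and foliations in positive characteristic*, Adv. Math. 277 (2015).

[OV] A. Ogus, V. Vologodsky, *Nonabelian Hodge theory in characteristic $p$*, Publ. Math. IHÉS 106 (2007).

[P1] A. Petrov, *Non-decomposability of the de Rham complex and non-semisimplicity of the Sen operator*, arXiv:2302.11389.

[P2] A. Petrov, *Decomposition of de Rham complex for quasi-$F$-split varieties*, preprint, 2025.

[Pr] S. Priddy, *Koszul resolutions*, Trans. Amer. Math. Soc. 152 (1970).

[R1] M. Raynaud, *Contre-exemple au "vanishing theorem" en caractéristique $p>0$*, in C. P. Ramanujam: a tribute, Springer, 1978.

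[R2] M. Raynaud, *"$p$-torsion" du schéma de Picard*, Astérisque 64 (1979).

[SGA3] M. Demazure, A. Grothendieck, *Schémas en groupes I*, Lecture Notes in Math. 151, 1970.

[Xu] D. Xu, *Lifting the Cartier transform of Ogus–Vologodsky modulo $p^n$*, Mém. Soc. Math. Fr. 163 (2019).
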